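# A criterion for quantitative sharpness in strongly correlated percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider monotone families of percolation models on $\mathbb Z^d$ that can be approximated, after a small change of parameter, by increasing finite-range functions of independent variables. We prove that every such family has a sharp phase transition on both sides of its critical point. At distance $\varepsilon$ from criticality, stretched exponential estimates hold at all scales larger than $\exp(C\log^2(1/\varepsilon))$. No finite-energy or Markov property is assumed. The criterion covers the Gaussian free field and, by a two-sided coupling with walks of finite length, random interlacements. In particular, the correlation length of the vacant set of random interlacements is at most quasi-polynomial in every dimension $d\ge3$. The main step shows that the Fourier spectrum of a connection event has no isolated pieces, unless the model is already off-critical.

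## 1. Introduction

### 1.1. Motivation

A percolation transition is sharp if connections decay rapidly throughout the subcritical phase and disconnections decay rapidly throughout the supercritical phase. Duminil-Copin, Goswami, Rodriguez and Severo [DGRS] proved this for level sets of the Gaussian free field, whose correlations are not summable. They presented their work as a first step towards a theory of strongly correlated models in general. With Teixeira, they later treated the vacant set of random interlacements in a series of three articles [DGRST1, DGRST2, DGRST3].

Both proofs start from approximations of range $L$ that are accurate up to a scale of order $\exp(L^c)$. Sharpness of the approximations is then carried to the original model by an interpolation through all scales. This requires path surgery designed for the model at hand, and it gives no bound on the scale at which off-critical behaviour begins.

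We show that the existence of the approximations is already enough. The reason is that a model of range $L$ becomes off-critical by the scale $\exp(C\log^2L)$, long before the approximation fails.

### 1.2. Main result

Let $d\ge2$ and let $I$ be a compact interval. Write $B_r$ for the $\ell^\infty$-ball of radius $r$ around the origin, and $\mathrm{Cr}_r=\{B_r\leftrightarrow B_{2r}^c\}$.

**Definition 1.1.** An *$L$-model* is a family $(\mathbb P^L_t)_{t\in I}$ of laws on $\{0,1\}^{\mathbb Z^d}$, invariant under the symmetries of $\mathbb Z^d$, of the form
$$\omega(x)=F\big((X_{x+y})_{y\in B_L}\big).$$
Here $F$ is increasing, and the $X_x$ are i.i.d. with law $\nu_t$ on a partially ordered Polish space. We require that

1. increasing functions are positively correlated under each $\nu_t$;
2. $t\mapsto\nu_t$ is $C^1$ in total variation, and $\frac{d}{dt}\nu_t(A)\ge L^{-1}\nu_t(A)\nu_t(A^c)$ for every increasing set $A$.

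**Definition 1.2.** A stochastically increasing family $(\mathbb P_t)_{t\in I}$ of laws on $\{0,1\}^{\mathbb Z^d}$ is *approximable* if there is $a\in(0,1)$ with the following property. For every large $L$ there is an $L$-model such that, with $\varepsilon_L=L^{-a}$,
$$\mathbb P_t[E]\le\mathbb P^L_{t+\varepsilon_L}[E]+r^de^{-L^a},\qquad \mathbb P^L_t[E]\le\mathbb P_{t+\varepsilon_L}[E]+r^de^{-L^a}\tag{1.1}$$
for all $r\ge1$, all increasing events $E$ depending on $B_r$, and all $t$ with $t,t+\varepsilon_L\in I$.

Let $t_*$ be the infimum of the $t$ for which an infinite cluster exists with positive $\mathbb P_t$-probability.

**Theorem 1.3.** *For every approximable family there are $c,C\in(0,\infty)$ such that the following holds. If $0<\varepsilon\le1/2$ and $t_*\pm\varepsilon\in I$, then for all $r\ge\exp(C\log^2(1/\varepsilon))$,*
$$\mathbb P_{t_*-\varepsilon}[\mathrm{Cr}_r]\le e^{-r^c}\qquad\text{and}\qquad\mathbb P_{t_*+\varepsilon}[B_r\not\leftrightarrow\infty]\le e^{-r^c}.$$

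Our main application is to the vacant set $\mathcal V^u$ of random interlacements, whose critical level satisfies $0<u_*<\infty$ [Sz, SS].

**Corollary 1.4.** *For $d\ge3$ there are $c,C$ depending only on $d$ such that, for $0<\varepsilon\le1/2$ and $r\ge\exp(C\log^2(1/\varepsilon))$,*
$$\mathbb P[B_r\leftrightarrow B_{2r}^c\text{ in }\mathcal V^u]\le e^{-r^c}\quad\text{if }u\ge u_*+\varepsilon,$$
$$\mathbb P[B_r\not\leftrightarrow\infty\text{ in }\mathcal V^u]\le e^{-r^c}\quad\text{if }u\le u_*-\varepsilon.$$

Theorem 1.3 applies equally to every monotone, lattice-symmetric local function of the occupation field of interlacements or of the free field, provided that its transition is non-trivial (see Section 6). Such models need not have any form of insertion or deletion tolerance. For free field level sets it gives another proof of the equalities $\tilde h=h_*=h_{**}$ of [DGRS], with no interpolation.

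We know of no published bound on the correlation length of $\mathcal V^u$. For Bernoulli percolation, Duminil-Copin, Kozma and Tassion [DKT] obtained $\exp(C\varepsilon^{-2})$. The inequality conjectured by Kozma and Nitzan [KN] has since been proved (see [Go]), and Feng [Fe] established polynomial decay at criticality. Those arguments use exact inequalities for independent edges, which are not available here. For the free field on the metric graph, exact formulas give the critical exponents [DPR].

A power of $1/\varepsilon$ is expected in Corollary 1.4, and we do not reach it. We also prove nothing at the critical point itself, and the passage from disconnection bounds to strong percolation remains the model-specific step carried out in [DGRS, Section 4] and [DGRST3].

### 1.3. Key strategy: gluing and doubling

Theorem 1.3 rests on an estimate that is uniform over all $L$-models.

**Proposition 1.5.** *There are $c,C,C_0,C_1$ depending only on $d$ with the following property. Let $L\ge C$, set $\rho_L=\lceil\exp(C_0\log^2L)\rceil$, and let $[t,t+1/L]\subset I$. Suppose that an $L$-model satisfies*
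$$\mathbb P^L_t[0\leftrightarrow B_{\rho_L}^c]\ge e^{-L}.\tag{1.2}$$
*Then there is $b\le\rho_L/L^2$ such that, for all $r\ge1$ and $A\subset B_r$,*
$$\mathbb P^L_{t+1/L}[B_r\not\leftrightarrow\infty]\le Ce^{-cr/b},\tag{1.3}$$
$$\mathbb P^L_{t+1/L}[A\leftrightarrow\infty]\ge\mathbb P^L_t[A\leftrightarrow B_{2r}^c]-Ce^{-cr/b}.\tag{1.4}$$
*If moreover $\mathbb P^L_t[B_L\not\leftrightarrow B^c_{L^{C_1}}]\le L^{-C_1}$, one can take $b\le L^{C_1}$.*

The proof has three steps.

First, we add sparse independent edges, whose effect is absorbed by a small increase of $t$. With their help, any two points can be connected locally with probability at least $L^{-C}$. This cost does not grow with the distance between the points.

Second, we deduce that after sprinkling, two distinct clusters rarely cross an annulus of aspect ratio $L^C$. We also show that either (1.3) and (1.4) hold, or every such annulus is disconnected with probability at least $L^{-C}$.

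Third, we rule out the last alternative. For a typical parameter, the spectral sample of a one-arm event has at most $L^C$ points. The two-arm estimate shows that it has no isolated pieces, so its size doubles whenever the scale is divided by $L^C$. After $C\log L$ such steps we reach a contradiction.

For interlacements we need one more ingredient. Let $\mathcal L^u(x)$ be the number of visits to $x$ by the interlacement at level $u$, normalized to have mean $u$. Let $\mathcal L^{u,L}$ be the occupation field obtained by starting a Poisson$(u/L)$ number of simple random walks $(w_0,\dots,w_{L-1})$ from every site.

**Proposition 1.6.** *Let $d\ge3$ and $a=1/200$, and let $u$ range over a compact subset of $(0,\infty)$. For large $L$, all $r\ge1$ and all increasing events $E$ depending on $B_r$,*
$$\mathbb P[\mathcal L^{u-L^{-a}}\in E]-r^de^{-L^a}\le\mathbb P[\mathcal L^{u,L}\in E]\le\mathbb P[\mathcal L^{u+L^{-a}}\in E]+r^de^{-L^a}.$$

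Several ideas are borrowed. Comparing two derivatives goes back to [AG], sprinkling around an explored cluster to [GM], and two-arm estimates to [AKN, Ce]. The covariance computation in Lemma 2.1 is close to the one-box estimate of [WY]. Looking for connected pairs along a path is reminiscent of [CMT]. Lemma 3.2 adapts the argument of Benjamini and Tassion [BT], as does [DGRS]. Bounding isolated pieces of the spectral sample by arm events is an idea from planar percolation [GPS]. The approximation $\mathcal L^{u,L}$, and the idea of cutting and reassembling trajectories with the soft local times of [PT], come from [DGRST2].

**Organization of the paper.** Sections 2, 3 and 4 carry out the three steps and prove Proposition 1.5. Section 5 deduces Theorem 1.3. Section 6 proves Proposition 1.6 and verifies the applications.

**Notation.** Distances are measured in the $\ell^\infty$-norm, and $B_r(x)=x+B_r$. Constants $c,C$ may change from line to line. In Sections 2–4 they depend only on $d$, and $L$ is large. By the FKG inequality we mean positive association of products of positively associated laws.

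We will use the following standard consequence of finite-range dependence and a Peierls argument. There is $c_0=c_0(d)>0$ such that, for any $L$-model and $s\ge L$,
$$\mathbb P^L_t[\mathrm{Cr}_s]\le c_0\quad\Longrightarrow\quad\mathbb P^L_t[\mathrm{Cr}_r]\le Ce^{-cr/s}\ \text{ for all }r.\tag{1.5}$$

## 2. Auxiliary edges and gluing

In Sections 2 and 3 we fix an $L$-model, a parameter $t$ and an integer $R$ such that
$$L^{\log L}\le R\le e^L,\qquad\mathbb P^L_t[0\leftrightarrow B^c_{R^3}]\ge e^{-L}.\tag{2.1}$$
No constant depends on $R$, which will be chosen in Section 4.

### 2.1. The enlarged model

Set $\ell=4L$. Give each pair $\{x,y\}$ with $0<|x-y|\le\ell$ an independent Poisson clock of rate one. Consider the graph with vertex set $\mathbb Z^d$ and two kinds of edges:

- *base edges*, between neighbouring open sites of a configuration with law $\mathbb P^L_u$;
- *auxiliary edges*, the pairs whose clock has rung by time $p$.

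From now on, connections refer to this graph. Let $Z_z$ consist of $X_z$ and the states of the auxiliary edges whose lexicographically smaller endpoint is $z$. The $Z_z$ are independent, and the edges at $x$ are determined by $Z_{B_\ell(x)}$.

For a local Boolean function $f$, put $\mathrm I(f)=\sum_z\mathbb E[\mathrm{Var}_{Z_z}f]$. If $f$ is increasing, Definition 1.1 and Russo's formula give
$$\sum_z\mathbb E[\mathrm{Var}_{X_z}f]\le L\,\partial_u\mathbb Ef,\qquad\mathrm I(f)\le L\,\partial_u\mathbb Ef+\partial_p\mathbb Ef.\tag{2.2}$$

**Lemma 2.1.** *If $u\ge t$, $A\subset B_r$ and $f=1\{A\leftrightarrow B_r^c\}$, then $\partial_p\mathbb Ef\le L^C\partial_u\mathbb Ef$.*

*Proof.* By (1.5) and (2.1), $\mathbb P^L_t[\mathrm{Cr}_\ell]>c_0$. By symmetry and a union bound, for each $0\le n\le\ell$ some $z$ with $z_1=n$ is joined to $0$ by base edges in $B_{2\ell}$ with probability at least $L^{-C}$. Reflect in the hyperplane $\{x_1=n\}$ and apply FKG, as in [Ce]. This connects $0$ to $2ne_1$ at polynomial cost. Each base edge is also present with probability at least $L^{-C}$. Hence, for $|x-y|\le\ell$, the indicator $Y$ that $x$ and $y$ are joined by base edges in $B_{CL}(x)$ has $\mathbb EY\ge L^{-C}$.

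Let $f^{xy}$ be the value of $f$ after adding the edge $\{x,y\}$. Since $fY=f^{xy}Y$, FKG gives
$$\mathbb EY\cdot\mathbb E[f^{xy}-f]\le\mathrm{Cov}(f,Y)\le2\sum_{z\in B_{CL}(x)}\mathbb E[\mathrm{Var}_{X_z}f].$$
For the second inequality, resample the variables on which $Y$ depends, one at a time. Now sum over $\{x,y\}$, and use $\partial_p\mathbb Ef=\sum\mathbb E[f^{xy}-f]$ together with (2.2). ∎

Take $\beta=L^{-C}$ with $C$ large. Write $P_{i,j}$ for the law with $u=t+i\beta$ and $p=j\beta$, where $0\le i\le3$ and $0\le j\le7$. Integrating Lemma 2.1 gives, for finite $A$,
$$P_{2,7}[A\leftrightarrow\infty]\le\mathbb P^L_{t+1/L}[A\leftrightarrow\infty].\tag{2.3}$$
For fixed $i$, the clocks couple the graphs $G_j$ at all *levels* $j$. For $\eta\le1$, a given clock rings between levels $j$ and $j+\eta$ with probability at least $\beta\eta/2$, independently of $G_j$.

**Lemma 2.2.** *There is $\theta=L^{-C}$ such that $P_{1,1}[0\leftrightarrow\{x_1>s\}\text{ in }B_{2s}]\ge\theta$ for all $\ell\le s\le R^2$.*

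*Proof.* By symmetry, it suffices to bound $\pi=P_{1,1}[0\leftrightarrow B_s^c]$ from below for $s=R^2$. Suppose that $\pi\le1/K$, where $K$ is a large power of $L$. Let $f=1\{0\leftrightarrow B^c_{Ks}\}$.

Choose $r$ uniformly in $\{1,\dots,Ks\}$, and determine $f$ by exploring the clusters in $B_{Ks}$ of the shell $B_r\setminus B_{r-\ell}$. Under $P_{i,i}$ with $i\le1$, each $Z_z$ is revealed with probability at most $C\ell^d\pi+C/K\le C\ell^d/K$. The OSSS inequality for product spaces [OSSS, DRT] bounds $\mathrm{Var}f$ by $2\,\mathrm I(f)$ times the largest of these probabilities. With (2.2), this yields
$$\frac d{di}\log P_{i,i}[f=1]\ge\frac{c\beta K}{L\ell^d}\ge L^2.$$
Thus $P_{0,0}[f=1]\le e^{-L^2}$. Since $Ks\le R^3$, this contradicts (2.1). ∎

### 2.2. Fresh copies

Let $D$ be the union of the $G_j$-clusters, in a finite set $\Lambda$, of a deterministic set of vertices. Let $j'\ge j$. The set $D$ and its edges are determined by an exploration that reveals the $X_z$ within distance $L+1$ of $D$, and the clocks up to level $j'$ of the pairs meeting $D$.

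Resample the revealed variables independently, and call the resulting graph at level $j'$ the *fresh copy* $G'$. It has the following properties.

**(F)** *Given the exploration, $G'$ has law $P_{i,j'}$ and is independent of the rings after level $j'$. It agrees with $G_{j'}$ on every edge that has an endpoint at distance greater than $\ell$ from $D$.*

In particular, a $G'$-path towards $D$, stopped at its first vertex within distance $\ell$ of $D$, is a path in $G_{j'}$. At most one further auxiliary edge attaches it to $D$. If $D$ is the cluster of a vertex $o$, we obtain
$$P_{i,j'+1}[o\leftrightarrow y\text{ in }\Lambda\cup\Lambda']\ge\tfrac\beta2\,E_{i,j}[\psi(D)],\qquad\psi(D)=P_{i,j'}[D\leftrightarrow y\text{ in }\Lambda'],\tag{2.4}$$
where $D$ is treated as deterministic in the definition of $\psi$.

### 2.3. A gluing cost independent of the scale

**Lemma 2.3.** *There is $\tau=L^{-C}$ such that, for $\ell\le s\le R^2$ and $x,y\in B_s$,*
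$$P_{1,4}[x\leftrightarrow y\text{ in }B_{L^3s}]\ge\tau.$$

*Proof.* We take $i=1$. All connections below occur in $B_{CL^2s}$.

*Step 1: many pairs on some path are connected.* For $1\le n\le L^2$, let $V_n$ be the size of the cluster of $0$ in $B_{2ns}$. Since $\log V_n\le CL$, there is $j\in[1,2]$ with
$$\sum_n\partial_jE_{1,j}[\log V_n]\le CL^3.\tag{2.5}$$
Let $v_n$ be the largest integer with $P_{1,j}[V_n\ge v_n]\ge\theta/2$. Since $1\le v_n\le e^{CL}$, some $n<L^2$ satisfies $v_{n+1}\le2v_n$.

Explore the $G_j$-cluster $D$ of $0$ in $\Lambda=B_{2(n+1)s}$. By Lemma 2.2, the event
$$\mathcal E=\{0\leftrightarrow\{x_1>s\}\text{ in }B_{2s}\}\cap\{|D|\le2v_n\}$$
has probability at least $\theta/2$. On $\mathcal E$, choose a set $\Gamma\subset D\cap B_{2s}$ of at least $s/\ell$ points with distinct first coordinates.

Let $G'$ be the fresh copy at level $j$. Call $x\in\Gamma$ *rich* if its $G'$-cluster in $\Lambda$ has at least $v_n$ vertices. Since $B_{2ns}(x)\subset\Lambda$, each $x$ is rich with conditional probability at least $\theta/2$. Let $M$ be the number of distinct $G'$-clusters in $\Lambda$ containing a rich point.

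The $\ell$-neighbourhood of $D$ has at most $C\ell^dv_n$ vertices. So all but $C\ell^d$ of these $M$ clusters have at least $v_n/2$ vertices outside it. Let $\mathcal K$ be such a cluster. By (F), each of its vertices outside the neighbourhood is joined in $G_j$ to some $w\in\mathcal K$ with $1\le d(w,D)\le\ell$. Let $\mathcal C(w)$ denote the $G_j$-cluster of $w$ in $\Lambda$. Summing over these $w$, we have $\sum_w|\mathcal C(w)|\ge|D|/4$, and therefore
$$\sum_w\log\Big(1+\frac{|\mathcal C(w)|}{|D|}\Big)\ge\log\frac54.$$
Each summand is the increase of $\log V_{n+1}$ caused by adding an auxiliary edge from $w$ to $D$. Different clusters $\mathcal K$ give different edges. Russo's formula and (2.5) now imply $E[M\mid\mathcal E]\le L^C$.

Fix an outcome of the exploration in $\mathcal E$ for which the conditional mean of $M$ is at most $L^C$. If $N$ is the number of rich points, then
$$N^2\le M\sum_{x,y\in\Gamma}1\{x\leftrightarrow y\text{ in }G'\cap\Lambda\}.$$
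By Cauchy–Schwarz, the now deterministic set $\Gamma$ satisfies
$$|\Gamma|^{-2}\sum_{x,y\in\Gamma}P_{1,2}[x\leftrightarrow y\text{ in }\Lambda]\ge L^{-C}.$$

*Step 2: a dense set of displacements.* It follows that at least $L^{-C}s$ vectors $z\in B_{4s}$, with distinct first coordinates, are connected to $0$ with $P_{1,2}$-probability at least $L^{-C}$. Reflection and FKG give the same type of bound for $2z_1e_1$. Combining the $d$ coordinate directions, we find $H\subset B_{8s}$ such that
$$|H|\ge L^{-C}s^d,\qquad P_{1,2}[0\leftrightarrow z]\ge L^{-C}\ \text{ for }z\in H.$$

*Step 3: all displacements.* Fix $0\le n\le s$. On the event in Lemma 2.2, select a vertex $\zeta$ of the cluster of $0$ in $B_{2s}$ with $n<\zeta_1\le n+\ell$. Let $\mu$ be its law, which has total mass at least $\theta$. Write $\tilde\zeta=(\zeta_1,-\zeta_2,\dots,-\zeta_d)$. Two applications of (2.4), the second to the reflected configuration, give
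$$P_{1,4}[0\leftrightarrow2ne_1]\ge\frac{\beta^2}4\sum_{\zeta,\zeta'}\mu(\zeta)\mu(\zeta')\,P_{1,2}[\zeta+\tilde\zeta'\leftrightarrow2ne_1].$$
The vector $\zeta+\tilde\zeta'-2ne_1$ is within distance $2\ell$ of $\zeta-\zeta'$, and two auxiliary edges cover the difference. By FKG, the last probability is therefore at least $L^{-C}$ whenever $\zeta+H$ meets $\zeta'+H$. By Cauchy–Schwarz, the $\mu\otimes\mu$-mass of such pairs is at least
$$\frac1{|H|}\sum_y\mu(y-H)^2\ge\frac{\theta^2|H|}{|B_{10s}|}\ge L^{-C}.$$
This treats even displacements along an axis. The general case follows by FKG, with one more auxiliary edge to correct parity. ∎

## 3. Local uniqueness after sprinkling

### 3.1. A two-arm estimate

An *$s$-cell* is a cube $x+[0,s)^d$ with $x\in s\mathbb Z^d$, and $x$ is its *mark*. Let $U(s,\lambda,m)$ be the event that there are two $G_j$-clusters in $B_{\lambda s}$, each meeting $B_{2s}$ and at least $m$ cells, which are not connected in $G_{j+\eta}\cap B_{6\lambda s}$.

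**Lemma 3.1.** *For $1\le i\le2$, $4\le j\le5$, $0<\eta\le1$, $\ell\le s\le R$ and $\lambda\le R$,*
$$P[U(s,\lambda,m)]\le(L/\eta)^C/m.$$

*Proof.* We first attach large clusters to marks. Explore the $G_j$-cluster $D$ of a vertex in $B_{\lambda s}$, and choose any $n$ cells that it meets. At least $nL^{-C}$ of them are at mutual distance at least $4L^3s$. By Lemma 2.3 and (F), their marks are attached to $D$ at level $j+\eta/2$ by local constructions that succeed independently, each with probability at least $\tau\beta\eta/4$. Thus, for some $K=(L/\eta)^C$, at least $n/K$ marks are attached, except with probability $e^{-n/K}$.

Put $\rho=KL^2$. We may assume that $m$ exceeds any given power of $L/\eta$, since otherwise the bound is trivial. We may also assume $m\le(C\lambda)^d$, since otherwise $U$ is empty. In particular $\lambda\ge10L^3\rho$.

Call a cluster *heavy* if it contains at least $m/K$ marks. Each cluster in the definition of $U$ leaves $B_{\rho s}$, and so meets at least $c\rho$ cells inside that ball. Take a union bound over starting points in $B_{2s}$. Outside an event of probability $Cs^de^{-cL^2}\le1/m$, every such cluster lies in a heavy cluster of $G_{j+\eta/2}\cap B_{2\lambda s}$ that contains a mark in $B_{2\rho s}$.

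It therefore suffices to bound, for fixed marks $x,y\in B_{2\rho s}$, the probability $q$ that both lie in heavy clusters of $G_{j+\eta/2}\cap B_{2\lambda s}$ but are not connected in $G_{j+\eta}\cap B_{6\lambda s}$.

Let $\Lambda=B_{4\lambda s}$, $j'\in[j+\eta/2,j+\eta]$ and $v\in s\mathbb Z^d\cap B_{\lambda s}$. With probability at least $q$, the points $x+v$ and $y+v$ lie in distinct heavy clusters of $G_{j'}\cap\Lambda$. Explore the cluster $D$ of $x+v$, and suppose that $y+v\notin D$. The following two events are increasing in the unexplored variables:

- $y+v$ lies in a heavy cluster of $\Lambda\setminus D$;
- a path in $B_{2L^3\rho s}(v)$ leads from $y+v$ to the $\ell$-neighbourhood of $D$.

By (F) and Lemma 2.3, the second has conditional probability at least $\tau$. By FKG, with probability at least $q\tau$ there is an absent auxiliary edge in $B_{3L^3\rho s}(v)$ between two distinct heavy clusters of $\Lambda$. Summing over $v$, the expected number of such edges in $\Lambda$ is at least $cq\tau\lambda^d/(L^3\rho)^d$.

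Now consider
$$\Psi=\sum_{\mathcal C}\min\Big\{1,\frac Km\,|\mathcal C\cap s\mathbb Z^d|\Big\}\le\frac{CK\lambda^d}m,$$
where the sum runs over the clusters in $\Lambda$. Adding an edge never increases $\Psi$, and merging two heavy clusters decreases it by one. Integrating Russo's formula over $j'$ gives
$$\frac{\beta\eta}2\cdot\frac{cq\tau\lambda^d}{(L^3\rho)^d}\le\frac{CK\lambda^d}m.$$
Hence $q\le(L/\eta)^C/m$. A union bound over $x$ and $y$ completes the proof. ∎

### 3.2. A finite-size criterion

Let $\lambda_0=2L^C$ with $C$ a sufficiently large integer, and let $\kappa=\lambda_0^{-d-1}$.

**Lemma 3.2.** *Suppose that $P_{2,6}[B_s\not\leftrightarrow B^c_{6\lambda_0s}]\le\kappa$ for some $\ell\le s\le R$. Then (1.3) and (1.4) hold with $b=\lambda_0s$.*

*Proof.* We take $i=2$. Call $x\in b\mathbb Z^d$ *good* if

1. $B_s(y)\leftrightarrow B_{6b}(y)^c$ in $G_6$ for every $y\in s\mathbb Z^d\cap B_{2b}(x)$;
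2. all vertices of $B_b(x)$ that are joined to $B_{3b}(x)^c$ in $G_6$ are connected to each other in $G_7\cap B_{3b}(x)$.

We claim that $0$ is good with probability tending to one as $L\to\infty$. The first condition fails with probability at most $C/\lambda_0$.

For the second, explore the union $D$ of the $G_6$-clusters in $B_{3b}$ of the shell $B_{3b}\setminus B_{3b-\ell}$. We may assume that $D$ meets every ball $B_s(y)$ in the first condition. Let $G'$ be the fresh copy at level $6$, and let $r_n=2b-nb/L^2$ for $0\le n\le L^2$.

We group the explored clusters into classes, starting from singletons. Step $n$ merges classes using only $G'$ and the new rings well inside $B_{r_n}\setminus B_{r_{n+1}}$, so different steps use independent variables. Let $N_n$ be the number of classes meeting $B_{r_n}$ before step $n$.

Suppose that at least two classes meet $B_{r_{n+1}}$, and let $A$ be the union of the clusters in one of them. Inside the annulus, choose $c\lambda_0/L^5$ concentric spheres of $s\mathbb Z^d$, at distance at least $10L^3s$ from each other and from its boundary. Both $A$ and $D\setminus A$ cross each sphere. Each sphere is connected, and all its points are within distance $s$ of $D$. So each sphere has a point $y$ such that $B_{3s}(y)$ meets both $A$ and $D\setminus A$.

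With probability at least $\tau$, a $G'$-path in $B_{3L^3s}(y)$ leads from $A$ to $D\setminus A$. Let $w'$ be its first vertex within distance $\ell$ of $D\setminus A$. Let $w$ be the last vertex up to $w'$ within distance $\ell$ of $A$. By (F), the portion from $w$ to $w'$ either lies in $G_6$ or is a single edge. Thus at most three new auxiliary edges join $A$ to another class meeting $B_{r_n}$.

The attempts on different spheres are independent, and each succeeds with probability at least $\tau\beta^3/8$. If $\lambda_0$ is large enough, they all fail with probability at most $e^{-L^2}$. There are at most $e^{CL}$ classes. So, with probability tending to one,
$$N_{n+1}\le\max\{1,N_n/2\}\quad\text{for all }n<L^2.$$
This forces $N_{L^2}\le1$, which proves the claim.

Goodness has bounded range of dependence on $b\mathbb Z^d$. By [LSS], the good sites dominate Bernoulli site percolation with density close to one. The usual Peierls estimate then gives the following for $r\ge20b$, outside an event of probability $Ce^{-cr/b}$: every $*$-connected subset of $b\mathbb Z^d\cap B_{2r}$ of diameter at least $r/4$ meets an infinite cluster of good sites.

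For neighbouring good sites, the path provided by the first condition at their midpoint crosses both annuli. An infinite good cluster therefore yields an infinite cluster of $G_7$, which absorbs every $G_6$-path crossing the annulus of one of its sites. Outside the exceptional event, $B_r\leftrightarrow\infty$ in $G_7$, and every $G_6$-path from $B_r$ to $B_{2r}^c$ is connected to infinity in $G_7$. Now (1.3) and (1.4) follow from (2.3). ∎

## 4. Doubling scheme

### 4.1. Setting of the proof

We show that the hypothesis of Lemma 3.2 holds at some scale.

**Lemma 4.1.** *There is an integer $R=R(d,L)$ with $L^{\log L}\le R\le\exp(C\log^2L)$ for which (2.1) is incompatible with*
$$P_{2,6}[B_s\not\leftrightarrow B^c_{6\lambda_0s}]\ge\kappa\qquad\text{for all }\ell\le s\le R.\tag{4.1}$$

*Proof of Proposition 1.5.* Choose $C_0$ so that $\rho_L\ge R^3$. Then (1.2) implies (2.1). By Lemma 4.1, we may apply Lemma 3.2 with some $s\le R$, and $b=\lambda_0s\le\rho_L/L^2$. Under the additional hypothesis, with $C_1$ large, Lemma 3.2 applies with $s=\ell$. ∎

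To prove Lemma 4.1 we need a two-arm estimate around a hole. Let $W(s,\lambda)$ be the event that two vertices of $B_{2s}\setminus B_s$ are each joined to $B^c_{\lambda s}$ in $G_j\setminus B_s$, but are not connected in $G_{j+\eta}\cap(B_{6\lambda s}\setminus B_s)$.

**Lemma 4.2.** *Assume (2.1) and (4.1). For $i,j,\eta$ as in Lemma 3.1, $\ell\le s\le R/(7\lambda_0)$ and $\lambda\le R$,*
$$P[W(s,\lambda)]\le(L/\eta)^C/\lambda.$$

*Proof.* We may assume $\lambda\ge100\lambda_0$. Put $s'=7\lambda_0s$. Let $W'$ be the event that there are two $G_j$-paths from $B_{2s'}$ to $B^c_{\lambda s}$, avoiding $B_{s'+\ell}$, which are not connected in $G_{j+\eta}\cap(B_{6\lambda s}\setminus B_s)$. Then $W\subset W'$.

Given all variables attached to sites outside $B_{s'}$, the event $W'$ is decreasing. The event $\mathcal D=\{B_s\not\leftrightarrow B^c_{6\lambda_0s}\text{ in }G_{j+\eta}\}$ is decreasing and independent of those variables. By FKG and (4.1), $P[W'\cap\mathcal D]\ge\kappa P[W']$.

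On $\mathcal D$, neither path is connected to $B_s$, so restoring $B_s$ does not join them. Hence $W'\cap\mathcal D\subset U(s',\lambda/(7\lambda_0),c\lambda/\lambda_0)$, and Lemma 3.1 applies. ∎

### 4.2. Proof of Lemma 4.1

Assume both (2.1) and (4.1). We choose the parameters in the following order:
$$\sigma=\kappa\theta,\qquad K=3L/\beta,\qquad M=\lceil4K/\sigma\rceil,\qquad\delta=\frac{\sigma}{LMK},\qquad\eta=\delta^2.$$
Next, take $\lambda$ to be a power of $L$ for which the bound in Lemma 4.2 is at most $\delta$. Let $N$ be an even integer of order $\log L$ with $N\ge\log L$ and $2^{N/2}>M$. Finally, set
$$r_n=(100\lambda)^{N-n}\ell\quad(0\le n\le N),\qquad R=300\lambda_0r_0.$$
All parameters up to $\lambda$ lie between $L^{-C}$ and $L^C$, so $R$ has the required size.

Let $f$ be the indicator of $\{0\leftrightarrow B_R^c\}$ in $G_j$, and let $f+\Delta$ be the same indicator in $G_{j+\eta}$. Take $j=i+3$ and integrate over $i\in[1,2]$. By (2.2), the integral of $\mathrm I(f)$ is at most $L/\beta$. By monotonicity, the integral of $E\Delta$ is at most $\eta$. We may therefore fix $i$ and $j$ such that
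$$\mathrm I(f)\le K,\qquad E\Delta\le3\eta.\tag{4.2}$$

Let $f=\sum_Sf_S$ be the orthogonal Efron–Stein decomposition with respect to the variables $Z_z$. Define a measure $\mathbb Q$ on finite sets by $\mathbb Q(\{S\})=E[f_S^2]$. We use the standard identities
$$E[f\mid Z_V]=\sum_{S\subset V}f_S,\qquad\int|S|\,d\mathbb Q=\mathrm I(f).$$
In particular,
$$\mathbb Q[|S|>M]\le\sigma/4.\tag{4.3}$$

*Step 1: the spectrum meets the bulk.* Let
$$A=\{10r_0\le|x|\le R/2\},\qquad A^+=\{5r_0\le|x|\le3R/4\}.$$
The disconnection event in (4.1) with $s=20r_0$ depends only on $Z_A$, and it forces $f=0$. So $g=E[f\mid Z_{A^c}]$ is at most $1-\kappa$. By Lemma 2.2,
$$\mathbb Q[S\cap A\neq\emptyset]=E[g(1-g)]\ge\kappa\theta=\sigma.\tag{4.4}$$

*Step 2: isolated pieces are rare.* For $n<N$, call $x\in S\cap A^+$ *$n$-isolated* if no $y\in S$ satisfies $r_{n+1}/4<|y-x|\le r_n$. We claim that
$$\mathbb Q\big[|S|\le M,\ S\text{ has an }n\text{-isolated point}\big]\le CMK\delta.\tag{4.5}$$

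Tile $\mathbb Z^d$ by large cubes of side $r_n$, shifted uniformly at random. Divide each into small cubes of side $r_{n+1}$. Select each large cube independently with probability $1/M$, and let $\mathcal R$ be the union of the selected ones. Call a small cube $B\subset\mathcal R$ *admissible* if it contains a point $z\in A^+$ such that $B_{r_n/4}(z)$ lies in a single large cube.

Fix a set $S$ as in (4.5), with an $n$-isolated point $x$. With probability at least $c$, the ball $B_{r_n/4}(x)$ lies in one large cube and $B_{r_{n+1}/4}(x)$ lies in one small cube. With conditional probability at least $1/(eM)$, this large cube is the only selected one that meets $S$. In that case $\emptyset\ne S\cap\mathcal R\subset B$ for an admissible $B$. So it suffices to prove, for every fixed tiling and selection, that
$$\sum_{B\text{ admissible}}\mathbb Q[\emptyset\ne S\cap\mathcal R\subset B]\le10K\delta.\tag{4.6}$$

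Let $\xi=Z_{\mathcal R^c}$, and set
$$g_B=E[f\mid\xi,Z_B],\qquad\Delta_B=E[\Delta\mid\xi,Z_B],\qquad q=E[\Delta\mid\xi].$$
The left side of (4.6) equals $E\sum_B\mathrm{Var}(g_B\mid\xi)$. Fix $\xi$. For any two values $\zeta,\zeta'$ of $Z_B$, we have
$$g_B(\zeta)-g_B(\zeta')\le\delta+\Delta_B(\zeta').\tag{4.7}$$

To see this, take $z$ as in the definition of admissibility and $s=2r_{n+1}$. Edges outside $B_s(z)$ do not depend on $Z_B$. Suppose that, with all other variables fixed, $f=1$ for the value $\zeta$ while $f+\Delta=0$ for the value $\zeta'$. A path realizing $f=1$ must then visit $B_s(z)$. Its portions before the first visit and after the last visit are not connected in $G_{j+\eta}\setminus B_s(z)$. Hence the translate of $W(s,\lambda)$ by $z$ occurs. This event is independent of $\xi$, because $7\lambda s\le r_n/4$, and its probability is at most $\delta$. This proves (4.7).

Now let $\zeta,\zeta'$ be independent copies of $Z_B$, and put $h=(g_B(\zeta)-g_B(\zeta'))_+$. Then $\mathrm{Var}(g_B\mid\xi)=E[h^2\mid\xi]$. Since $f$ is Boolean, $E[h\mid\xi]\le E[\mathrm{Var}_{Z_B}f\mid\xi]$. By (4.7),
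$$h^2\le(\delta+q)h+\tfrac12h^2+\tfrac12\big(\Delta_B(\zeta')-q\big)^2.$$
The cubes $B$ are disjoint, so orthogonality gives $\sum_B\mathrm{Var}(\Delta_B\mid\xi)\le\mathrm{Var}(\Delta\mid\xi)\le q$. Therefore
$$\sum_B\mathrm{Var}(g_B\mid\xi)\le2(\delta+q)\sum_BE[\mathrm{Var}_{Z_B}f\mid\xi]+q.$$
By orthogonality again, the left side is also at most $1$. Use the displayed bound when $q\le\delta$, and the bound $1\le q/\delta$ otherwise. With (4.2), we obtain
$$E\sum_B\mathrm{Var}(g_B\mid\xi)\le4\delta\,\mathrm I(f)+E[q]/\delta\le4K\delta+3\delta.$$
This proves (4.6), and hence (4.5).

*Step 3: doubling.* Summing (4.5) over $n<N$ gives at most $CN\sigma/L\le\sigma/4$. By (4.3) and (4.4), there is thus a set $S$ with $|S|\le M$ that meets $A$ and has no $n$-isolated point for any $n<N$.

Start from one point of $S\cap A$. For $n=0,2,\dots,N-2$ in turn, keep every current point $x$ and add a partner $y\in S$ with $r_{n+1}/4<|y-x|\le r_n$. All points stay within distance $2r_0$ of the first one. They therefore stay in $A^+$, and partners always exist. Two lines of descent that separate at step $n$ end at distance at least
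$$r_{n+1}/4-2\sum_{m\ge n+2}r_m>0.$$
Hence $|S|\ge2^{N/2}>M$, a contradiction. ∎

## 5. Proof of Theorem 1.3

Constants may now depend on the family, and $L$ is large. We first pass each alternative for the $L$-model to the original model. Note that $\rho_{L^2}^{\,d}$ is negligible compared with $e^{L^a/2}$.

**Lemma 5.1.** *If (1.2) fails and $t-2\varepsilon_L\in I$, then $\mathbb P_{t-2\varepsilon_L}[\mathrm{Cr}_r]\le\exp(-r^{a/5})$ for all $r\ge\rho_L^2$. In particular, $t-2\varepsilon_L\le t_*$.*

*Proof.* A union bound and (1.1) give $\mathbb P_{t-\varepsilon_L}[\mathrm{Cr}_{\rho_L}]\le c_0/2$.

Suppose that $\mathbb P_u[\mathrm{Cr}_s]\le c_0/2$ for some large $s$. By (1.1), the $s$-model at parameter $u-\varepsilon_s$ satisfies the hypothesis of (1.5). Applying (1.1) once more, we get, for $s^2\le r\le s^4$,
$$\mathbb P_{u-2\varepsilon_s}[\mathrm{Cr}_r]\le Ce^{-cs}+Cr^de^{-s^a}\le\exp(-r^{a/5}).$$
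Iterate along $s=\rho_L,\rho_L^2,\rho_L^4,\dots$. The total further change of parameter is at most $\varepsilon_L$. ∎

**Lemma 5.2.** *If (1.2) holds and $t+5\varepsilon_L\in I$, then for every $A\subset B_{\rho_L}$,*
$$\mathbb P_{t+5\varepsilon_L}[A\leftrightarrow\infty]\ge\mathbb P^L_{t+1/L}[A\leftrightarrow\infty]-3e^{-L^a/2}.$$
*In particular, $\mathbb P_{t+5\varepsilon_L}[B_{\rho_L}\not\leftrightarrow\infty]\le4e^{-L^a/2}$ and $t+5\varepsilon_L\ge t_*$.*

*Proof.* Set $L_n=L^{2^n}$, $u_0=t$, $u_{n+1}=u_n+3\varepsilon_{L_n}$ and $e_n=\exp(-L_n^a/2)$. Define
$$q_n(A)=\mathbb P^{L_n}_{u_n+1/L_n}[A\leftrightarrow\infty].$$
By (1.3), $q_0(B_{\rho_L})\ge1-e_0$. Two applications of (1.1) give
$$\mathbb P^{L_{n+1}}_{u_{n+1}}\big[A\leftrightarrow B^c_{2\rho_{L_{n+1}}}\big]\ge q_n(A)-e_n.$$
If $q_n(B_{\rho_L})\ge1/2$, this and a union bound over $B_{\rho_L}$ verify (1.2) for $(L_{n+1},u_{n+1})$. Then (1.4) yields $q_{n+1}(A)\ge q_n(A)-2e_n$. By induction, $q_n(A)\ge q_0(A)-3e_0$ for all $n$.

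Finally, apply (1.1) to the event $\{A\leftrightarrow B_r^c\}$. Let $n\to\infty$, and then $r\to\infty$. ∎

Let $L_\varepsilon\le\varepsilon^{-C}$ be large and satisfy $16\varepsilon_{L_\varepsilon}\le\varepsilon$. All parameters used below lie in $[t_*-\varepsilon,t_*+\varepsilon]$.

*The subcritical bound.* Take $L=L_\varepsilon$. By Lemma 5.2, (1.2) fails at $t_*-6\varepsilon_L$. Lemma 5.1 then gives the required estimate for $r\ge\rho_L^2$.

*The supercritical bound.* Let $L\ge L_\varepsilon$. By Lemma 5.1, (1.2) holds at every $t\ge t_*+3\varepsilon_L$. Put $t_1=t_*+\varepsilon/2$. Lemma 5.2 gives $\mathbb P_{t_1}[B_{\rho_L}\not\leftrightarrow\infty]\le4e^{-L^a/2}$. Since $L\ge L_\varepsilon$ is arbitrary,
$$\mathbb P_{t_1}[B_r\not\leftrightarrow\infty]\le\exp\big(-e^{c\sqrt{\log r}}\big)\qquad\text{for }r\ge\rho_{L_\varepsilon}.$$
This decays faster than any power of $r$. By (1.1), for every $L\ge\rho_{L_\varepsilon}$ the $L$-model at $t_1+\varepsilon_L$ therefore satisfies the additional hypothesis of Proposition 1.5. Thus (1.3) holds with $b\le L^{C_1}$, and Lemma 5.2 gives
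$$\mathbb P_{t_*+\varepsilon}\big[B_{L^{C_1+1}}\not\leftrightarrow\infty\big]\le4e^{-L^a/2}\qquad\text{for all }L\ge\rho_{L_\varepsilon}.$$
Since $\log\rho_{L_\varepsilon}\le C\log^2(1/\varepsilon)$, the theorem follows. ∎

## 6. Proof of Proposition 1.6 and applications

### 6.1. Cutting and gluing trajectories

Put $\alpha=1/100$ and $n=\lfloor L^{1-\alpha}\rfloor$. Let $\mu=\sum_xP_x$ be the simple random walk measure on paths $w=(w_0,\dots,w_{L-1})$. Write $p_n$ for the transition probabilities and $g$ for the Green function. Consider two transition densities with respect to $\mu$:
$$k_{\rm cut}(w,w')=p_n(w_{L-1},w'_0),\qquad k_{\rm glue}(w,w')=\frac1{n^2}\sum_{L-n\le i<L}\ \sum_{0\le j<n}1\{w_i=w'_j\}.$$
Both integrate to one in either variable. Let $k$ be one of them.

Fix a large integer $m$ and $v\in[u/2,2u]$. Sample initial paths from a Poisson process of intensity $v\mu/(mL)$. From each initial path $w^0$, run an independent Markov chain $w^1,\dots,w^m$ with kernel $k$. We call $w^1,\dots,w^m$ the *pieces*, and let $\mathcal M$ be the total occupation field of all pieces.

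For $k_{\rm cut}$, the pieces of a chain are disjoint time intervals of one simple random walk. Filling in the gaps gives a coupling with
$$\mathcal M\le\mathcal L^{v(1+n/L),\,m(L+n)}.\tag{6.1}$$

For $k_{\rm glue}$, a transition chooses $i$ and $j$ uniformly, and translates an independent walk so that $w'_j=w_i$. Keep each piece from its entry time $j$ up to, but not including, its exit time $i$. The kept portions concatenate to a simple random walk with at least $m(L-2n)$ points. Hence
$$\mathcal M\ge\mathcal L^{v(1-2n/L),\,m(L-2n)}.\tag{6.2}$$
In both cases the starting points of the long walks are Poisson with intensity $v/(mL)$, as required.

It remains to compare the pieces with a Poisson process. Only the finitely many chains started within distance $CmL$ of $B_r$ matter, and we discard the others.

We use the soft local time construction [PT, Section 4]. Let $\Pi$ be a Poisson process of pairs $(w',y)$ with intensity $\mu\otimes dy$, where $y\ge0$. Start with the function $T=0$, and generate the pieces one at a time. To generate the successor of $w$, add to $T$ the smallest multiple $\chi\,k(w,\cdot)$ for which the graph of $T$ reaches a new point of $\Pi$, and select that point. The selected paths have the law of the pieces. The multipliers $\chi$ are i.i.d. standard exponentials, independent of the chains.

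Let $T$ be the final function. For $w'$ meeting $B_r$, we have $E[LT(w')]=v$. Call $w'$ *regular* if
$$\sup_x\sum_{j<n}g(x,w'_j)\le n^{3/4}.$$

**Lemma 6.1.** *A simple random walk path is regular with probability at least $1-e^{-L^\alpha}$. For every regular $w'$ meeting $B_r$, and uniformly in $m$,*
$$E\big(|LT(w')-v|-vL^{-\alpha}\big)_+\le Ce^{-L^\alpha}.$$

*Proof.* We use Kac's moment bound. Let $J$ be a sum of nonnegative adapted terms, and suppose that the conditional expectation of the remaining sum, including the current term, never exceeds $\gamma$. Then
$$E[J^q]\le q!\,\gamma^{q-1}E[J]\qquad\text{for all integers }q\ge1.\tag{6.3}$$

For $J=\sum_{j<n}g(x,w'_j)$, one can take $\gamma=C\sqrt n$. If $|x-w'_0|>2n$, this sum is at most $C$. A union bound over the remaining $x$ proves the first assertion.

Now fix a regular $w'$. For a single chain, let $J=L\sum_{l<m}k(w^l,w')$. We check that (6.3) holds with $\gamma=L^{-1/5}$.

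For $k_{\rm cut}$, the heat kernel bound shows that the expected remainder is at most
$$CL\sum_{l\ge0}(n+lL)^{-3/2}\le L^{-1/5}.$$

For $k_{\rm glue}$, the variable $J$ is the sum of $\phi(x)=Ln^{-2}\sum_{j<n}1\{w'_j=x\}$ over the last $n$ positions of each path. Reveal these positions one step at a time. By regularity, the rest of the current path contributes at most $Ln^{-2}n^{3/4}$ in expectation. A position $l$ paths later involves at least $l(L-2n)$ fresh steps. The later paths therefore contribute at most
$$Cn\sum_x\phi(x)\sum_{l\ge1}(lL)^{-3/2}\le CL^{-1/2}.$$
The total is again at most $L^{-1/5}$.

Replace each $\chi$ by $\min\{\chi,L^\alpha\}$. This changes $LT(w')$ by $ve^{-L^\alpha}$ in mean. The resulting variable $\bar T$ is a Poisson sum over chains of terms bounded by $L^\alpha J$. The integral of $J$ against the intensity of chains is $v$. By (6.3) and the exponential formula for Poisson processes,
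$$\log E\exp\big(z(\bar T-E\bar T)\big)\le2vz^2L^{2\alpha}\gamma\qquad\text{whenever }|z|L^\alpha\gamma\le\tfrac12.$$
Take $z=\pm cL^{-3\alpha}/\gamma$. Deviations larger than $vL^{-\alpha}$ then contribute at most $C\exp(-cL^{1/5-4\alpha})$ to the expectation in the lemma. ∎

*Proof of Proposition 1.6.* Add a point $(w',y)$ to $\Pi$. The construction is unchanged until $T(w')$ reaches $y$. So the added point is selected exactly when $y\le T(w')$ in the original construction, up to a null event.

By the Mecke formula, the expected number of selected points above height $y_+$ whose path meets $B_r$ is
$$\int_{w'\cap B_r\ne\emptyset}E\big(T(w')-y_+\big)_+\,d\mu(w').$$
Likewise, the expected number of unselected points below height $y_-$ is the integral of $E(y_--T(w'))_+$.

Take $y_\pm=v(1\pm L^{-\alpha})/L$. Use Lemma 6.1 for regular paths, and bound both integrands by $v/L$ for the others. Both integrals are then at most $C(r+L)^de^{-L^\alpha}$. Outside an event of that probability,
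$$\mathcal L^{v(1-L^{-\alpha}),L}\le\mathcal M\le\mathcal L^{v(1+L^{-\alpha}),L}\quad\text{on }B_r.\tag{6.4}$$

Finally, $\mathcal L^{u,N}\to\mathcal L^u$ in law on every finite set $V$ as $N\to\infty$. Indeed, by time reversal, the intensity of walks that first enter $V$ at $x$ at time $i$ is $u/N$ times the probability that a walk from $x$ does not return to $V$ within $i$ steps. The sum over $i<N$ converges to $u$ times the equilibrium measure of $V$ at $x$, and the remaining lengths tend to infinity in probability.

Combine (6.4) with (6.1) for $v=u/(1-L^{-\alpha})$, and with (6.2) for $v=u/(1+L^{-\alpha})$. Then let $m\to\infty$. The change of intensity is at most $CL^{-\alpha}\le L^{-a}$, and the error is at most $r^de^{-L^a}$. ∎

### 6.2. Verification of the hypotheses

An $L$-model is also an $L'$-model for every $L'\ge L$. In Definition 1.2 it is therefore enough to find $CL$-models, after decreasing $a$.

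*Random interlacements.* Let $X_x$ be the Poisson process of walks of length $L$ started at $x$, translated to the origin. It is positively associated. For a monotone event $A$, the Poincaré inequality for Poisson processes gives
$$\nu_u(A)\nu_u(A^c)\le u\,\Big|\frac d{du}\nu_u(A)\Big|.$$
Every increasing, lattice-symmetric local function of $\mathcal L^{u,L}$ thus defines a $CL$-model with $t=u$. For decreasing functions, reverse the order and take $t=-u$. In both cases, Proposition 1.6 gives (1.1). Applying Theorem 1.3 to $\mathcal V^u=\{\mathcal L^u=0\}$ on a compact interval around $u_*$, and using monotonicity in $u$, proves Corollary 1.4.

*The free field.* By [DGRS, Section 3.1], there are fields $\varphi^L$ with symmetric law such that
$$\mathbb P\Big[\max_{B_r}|\varphi-\varphi^L|\ge\varepsilon\Big]\le Cr^d\exp\big(-c\varepsilon^2L^{(d-2)/2}\big).$$
Each $\varphi^L_x$ is a linear combination of independent standard Gaussians located within distance $L$ of $x$. The coefficients are nonnegative and translation invariant, with total mass $m_L\le CL$.

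Group the Gaussians by site and shift each of them by $t/m_L$. This shifts $\varphi^L$ by $t$. The Gaussian isoperimetric inequality gives
$$\frac d{dt}\nu_t(A)\ge\frac c{m_L}\,\nu_t(A)\nu_t(A^c)$$
for increasing $A$. Hence every increasing, lattice-symmetric local function of $\varphi+t$ defines an approximable family.
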